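\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Correlations of every order along quadratic forms modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_0,\dots,Q_k$ be pairwise coprime quadratic forms in two or more variables, each with a nonsingular zero modulo $p$. For every $k$, we determine the smallest Gowers norm of $f_0$ that controls $\E_w f_0(Q_0(w))\cdots f_k(Q_k(w))$. This is the quadratic analogue of the Gowers--Wolf conjecture. We also prove the theorems of Szemer\'edi and Brauer for such systems modulo $p$, the first with a necessary and sufficient condition.
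\end{abstract}

\maketitle

\section{Introduction}
Erd\H{o}s and Graham asked whether every finite coloring of $\mathbb N$ has a monochromatic Pythagorean triple. Since conics are parametrized by binary quadratic forms, this question and its relatives in \cite{Fra} lead to the following one.

\begin{problem}\label{prob}
Given quadratic forms $Q_0,\dots,Q_k$, for which bounded functions $f_0,\dots,f_k$ can the average
$$\Lambda(f_0,\dots,f_k)=\E_w\, f_0(Q_0(w))\cdots f_k(Q_k(w))$$
be large?
\end{problem}

Over the integers, the work of Frantzikinakis and Host \cite{FH} and of Frantzikinakis, Klurman, and Moreira \cite{FKM} treats general colorings two forms at a time. Leng \cite{Leng} showed that pairs suffice to recover the two-color theorem of Heule, Kullmann, and Marek \cite{HKM}, and he points to triple correlations as the obstacle to the direct approach. Triples have been handled for special multiplicative systems \cite{FM,AM}. For general families of four or more binary forms, we know of no earlier method even modulo a prime.

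We answer Problem~\ref{prob} modulo a prime for every $k$, under a splitting hypothesis that is automatic for forms of rank at least three. This falls short of the Erd\H{o}s--Graham problem: we prove nothing about colorings of $\mathbb N$.

Fix $k\ge1$ and quadratic forms $Q_0,\dots,Q_k\in\Z[w_1,\dots,w_n]$ of rank at least two that are pairwise coprime over $\mathbb Q$. A quadratic form over a finite field of odd order is \emph{admissible} if it has rank at least three or is a product of two independent linear forms. Equivalently, it has a nonsingular zero. An odd prime is admissible if every $Q_i$ is admissible modulo that prime. The admissible primes have positive density, and they include all large primes when every $Q_i$ has rank at least three. An \emph{identity of degree $j\ge1$} is a relation
$$c_0Q_0^j+\dots+c_kQ_k^j=0,\qquad c_i\in\Z.$$
From now on $\Lambda$ is averaged over $w\in\F_p^n$.

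\begin{theorem}\label{thm:true}
Let $d\ge0$, and suppose that $c_0=0$ in every identity of degree greater than $d$. For every $\varepsilon>0$ there is $\delta>0$ such that the following holds. If $p>1/\delta$ is admissible, $f_0,\dots,f_k:\F_p\to\mathbb C$ are bounded by $1$, and $\|f_0\|_{U^{d+1}}\le\delta$, then $|\Lambda(f_0,\dots,f_k)|\le\varepsilon$.
\end{theorem}

Such a $d$ always exists, since high powers of pairwise non-proportional polynomials are linearly independent \cite{Rez}. The order $d+1$ is optimal. Indeed, given an identity of degree $d$ with $c_0\neq0$, the functions $f_i(z)=e^{2\pi\sqrt{-1}\,c_iz^d/p}$ have $\Lambda=1$ and $\|f_0\|_{U^d}\to0$.

\begin{theorem}\label{thm:density}
The following are equivalent.
\begin{enumerate}
\item Every identity satisfies $c_0+\dots+c_k=0$.
\item For every $\alpha>0$ there is $c>0$ such that, for all large admissible $p$ and all $A\subseteq\F_p$ with $|A|\ge\alpha p$, at least $cp^n$ vectors $w$ satisfy $Q_0(w),\dots,Q_k(w)\in A$.
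\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:color}
Suppose that every identity satisfies $c_1+\dots+c_k=0$. For every $r$ there is $c>0$ such that, for all large admissible $p$ and all $r$-colorings of $\F_p$, at least $cp^n$ vectors $w$ make $Q_0(w),\dots,Q_k(w)$ monochromatic.
\end{theorem}

The two conditions hold if $(Q_0,\dots,Q_k)$ takes the value $(1,1,\dots,1)$ or $(0,1,\dots,1)$, respectively, at some complex point. For example, apply Theorem~\ref{thm:color} to $2w_1w_2$, $w_1^2+w_2^2$, and the forms $w_1^2+2jw_1w_2-w_2^2$.

\begin{corollary}
Fix $r$ and $J$. Let $p$ be a large prime modulo which $-1$ and the numbers $j^2+1$, $1\le j\le J$, are squares. Then every $r$-coloring of $\F_p$ has $\gg_{r,J}p^2$ solutions of $x^2+y^2=z^2$ for which $y$, $z$, and the whole progression $x-Jy,\dots,x+Jy$ have one color.
\end{corollary}

For linear forms, the analogue of Theorem~\ref{thm:true} was conjectured by Gowers and Wolf \cite{GW}, and proved by Green and Tao \cite{GTreg}, Altman \cite{Alt}, and Manners \cite{Man2}. Peluse \cite{Pel} and Kuca \cite{Kuc} treat progressions $x+P_i(y)$ in finite fields. These arguments obtain Gowers norms by applying Cauchy--Schwarz along variables that enter linearly. Exponential sums handle various short nonlinear patterns, including single diagonal equations; see \cite{CGS,Lin,GS,BC}. For nondegenerate binary quadratic forms no variable enters linearly, and a typical level set contains no line.

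We replace the iterated Cauchy--Schwarz argument by a comparison of entropies. First we replace $f_1,\dots,f_k$ by dual functions, whose values can be estimated by sampling. We then construct a bounded set of affine substitutions with two properties. On this set, the dual functions can be recovered from a small number of samples. On the same set, the arguments of $f_0$ become pairwise independent \emph{linear} forms. A Gowers uniform $f_0$ therefore looks like a string of independent mean-zero variables, and cannot correlate with a string that has a short description.

\subsection{Acknowledgements}
Passing to dual functions is the device that Manners \cite{Man2} calls stashing; see also \cite{Pel}. The sampling argument comes from the lower bound of Katz and Trevisan for locally decodable codes \cite{KT}. The link between such codes and dual functions appears in work of Bri\"et and Gopi \cite{BG}. Claim~\ref{claim:inj} was suggested by the Magnus embedding of free metabelian groups \cite{Mag}. Our use of periodic nilsequences is in the spirit of \cite{CS,Leng2}.

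\section{Notation and conventions}
Averages over finite sets are uniform, and $\|\cdot\|_{U^s}$ is the Gowers norm on the additive group of the field. We use the generalized von Neumann inequality \cite[Lemma 11.4]{TV}: if $f:\F_q\to[-1,1]$, the elements $u_1,\dots,u_m\in\F_q$ are distinct, and $1\le m\le s$, then
\begin{equation}\label{eq:gvn}
\bigl|\E_{a,c\in\F_q}f(a+u_1c)\cdots f(a+u_mc)\bigr|\le\|f\|_{U^s}.
\end{equation}

In a nilmanifold $G/\Gamma$, the group $G$ is connected and simply connected. Filtrations $G=G_0=G_1\supseteq G_2\supseteq\cdots$ consist of connected rational subgroups. A \emph{polynomial sequence} is a map $g(w)=\exp\sum_{\mathbf i}w^{\mathbf i}X_{\mathbf i}$ on $\Z^n$ with $X_{\mathbf i}\in\log G_{|\mathbf i|}$. These sequences form a group. We call $g$ \emph{$p$-periodic} if $g(w)\Gamma$ depends only on $w$ modulo $p$. A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$.

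We quote two results. The first is the periodic form \cite{Man1,CSz} of the inverse theorem of Green, Tao, and Ziegler \cite{GTZ}, together with its converse \cite[Appendix G]{GTZ4}.

\begin{theorem}\label{thm:inverse}
Given $s\ge1$ and $\delta>0$, there are finitely many filtered nilmanifolds of degree at most $s$ with the following property. If $f:\F_p\to\mathbb C$ is bounded by $1$ and $\|f\|_{U^{s+1}}\ge\delta$, then $|\E_xf(x)F(g(x)\Gamma)|\gg_{s,\delta}1$ for one of these nilmanifolds, a $p$-periodic polynomial sequence $g$, and a function $F$ of Lipschitz norm $O_{s,\delta}(1)$. Conversely, such a correlation implies $\|f\|_{U^{s+1}}\gg_{s,\delta}1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8.6]{GT}}]\label{thm:leibman}
Fix $n$, a filtered nilmanifold $G/\Gamma$, a Lipschitz function $F$ on it, and $\delta>0$. There are a constant $C$ and a finite set of nonzero horizontal characters with the following property. If $g$ is a polynomial sequence and $|\E_{w\in[M]^n}F(g(w)\Gamma)-\int F|\ge\delta$, then for some $\eta$ in this set and every $\mathbf i\ne0$, the coefficient of $\binom{w}{\mathbf i}$ in $\eta(g(w))$ is within $CM^{-|\mathbf i|}$ of an integer.
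\end{theorem}

\begin{lemma}\label{lem:periodic}
If a polynomial $\varphi:\Z^n\to\R/\Z$ of degree less than $p$ has period $p$ in each variable, then $p(\varphi-\varphi(0))=0$.
\end{lemma}
\begin{proof}
Let $\partial$ be the difference operator in one of the variables. Since $\partial^p\varphi=0$,
$$0=((1+\partial)^p-1)\varphi=\Bigl(1+\tfrac1p\tbinom p2\partial+\dots+\partial^{p-2}\Bigr)p\,\partial\varphi .$$
The operator in parentheses has integer coefficients and is unipotent on polynomials. Hence $p\,\partial\varphi=0$.
\end{proof}

\section{Reducing to a uniformity estimate}\label{sec:reduce}
The heart of the paper is control by \emph{some} Gowers norm, whose order may depend on $\varepsilon$.

\begin{theorem}\label{thm:control}
For every $k\ge1$ and $\varepsilon>0$ there are $s\in\mathbb N$ and $\delta>0$ such that the following holds. Let $q>1/\delta$ be an odd prime power. Let $Q_0,\dots,Q_k$ be nonzero, pairwise coprime quadratic forms on $\F_q^n$, with $Q_0$ admissible. If $f_0,\dots,f_k:\F_q\to\mathbb C$ are bounded by $1$ and $\|f_0\|_{U^s}\le\delta$, then $|\E_{w\in\F_q^n}\prod_if_i(Q_i(w))|\le\varepsilon$.
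\end{theorem}

In this section we deduce the theorems of the introduction from it. We may take all functions to be real.

\subsection{Graded models}
A failure of any of our assertions gives a sequence of admissible primes tending to infinity, and we pass to an ultraproduct along it. Thus $p$ is now an unbounded prime, $\F={}^*\Z/p\,{}^*\Z$, and $\F$ and $\F^n$ carry Loeb measure. An admissible form takes each nonzero value $p^{n-1}(1+O(1/p))$ times. So each $Q_i:\F^n\to\F$ preserves measure, and $\Lambda$ is defined on $L^\infty(\F)^{k+1}$. On bounded sets it is continuous for the $L^1$ norm.

Nilmanifolds and horizontal characters are standard, and polynomial sequences are internal. We write $g(w)\Gamma$ also for its standard part in $G/\Gamma$.

\begin{lemma}\label{lem:equi}
Let $g$ be a $p$-periodic polynomial sequence with $g(0)=1$. If no nonzero horizontal character is integer-valued on $g$, then $g(w)\Gamma$ is Haar distributed.
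\end{lemma}
\begin{proof}
Otherwise apply Theorem~\ref{thm:leibman} with $M=p^2$. By Lemma~\ref{lem:periodic}, the coefficients of the resulting polynomial $\eta\circ g$ are multiples of $1/p$. They are also within $O(p^{-2})$ of integers, so they are integers.
\end{proof}

A \emph{graded nilmanifold} is a nilmanifold whose Lie algebra has a grading $\g=\bigoplus_{j\ge1}\g_j$ such that $D_x\Gamma\subseteq\Gamma$ for all $x\in\Z$. Here $D_x$ is the endomorphism of $G$ that acts on $\g_j$ by $x^j$. A \emph{model} is a graded nilmanifold together with an element $a\in{}^*G$ for which $x\mapsto D_xa$ is $p$-periodic. We denote it by the resulting map
$$\pi:\F\to G/\Gamma,\qquad\pi(x)=(D_xa)\Gamma.$$
The model is \emph{reduced} if no nonzero horizontal character is integer-valued on $x\mapsto D_xa$. In that case $\pi$ is Haar distributed, by Lemma~\ref{lem:equi}. Let $\cZ$ be the $\sigma$-algebra generated by all models.

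\begin{lemma}\label{lem:models}
\begin{enumerate}
\item The map $\pi$ of any model is also the map of a reduced model on a graded rational subgroup.
\item If $f\in L^\infty(\F)$ and $\E(f\mid\cZ)=0$, then $\|f\|_{U^s}=0$ for every $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $\eta\ne0$ is integer-valued on $D_xa$. Write $\eta\circ D_x=\sum_jx^j\eta_j$. By inverting a Vandermonde matrix, we express a nonzero multiple of each $\eta_j$ as an integer combination of the $\eta\circ D_x$. We may therefore assume that $\eta\circ D_x=x^j\eta$. Then $G'=\ker\eta$ is graded and rational.

Write $\eta(\Gamma)=e\Z$ with $e\ge1$. Since $e$ divides $\eta(D_ea)$, some $\gamma\in{}^*\Gamma$ has $(D_ea)\gamma\in{}^*G'$. Choose $e'$ with $ee'\equiv1\pmod p$, and put $a'=D_{e'}((D_ea)\gamma)\in{}^*G'$. Then $D_xa'$ and $D_xa$ agree modulo ${}^*\Gamma$ for all $x$. We conclude by induction on $\dim G$.

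(2) Otherwise, by Theorem~\ref{thm:inverse}, $f$ correlates with $F(g(x)\Gamma)$ for a continuous $F$ and a $p$-periodic $g$. Write $g(0)=c\gamma$ with $c$ bounded and $\gamma\in{}^*\Gamma$. Replacing $g$ by $c^{-1}g\gamma^{-1}$ and translating $F$, we may assume that $g(0)=1$.

Let $\widehat G$ be the group of polynomial sequences $h:\Z\to G$ with $h(0)=1$, and let $\widehat\Gamma$ be the lattice of $\Gamma$-valued ones. The Lie algebra $\bigoplus_jt^j\log G_j$ is graded, and $(D_xh)(t)=h(xt)$ preserves $\widehat\Gamma$. The element $a=g$ defines a model, and evaluating $D_xg$ at $t=1$ recovers $g(x)\Gamma$. So $F(g(x)\Gamma)$ is $\cZ$-measurable, a contradiction.
\end{proof}

All the $Q_i$ are admissible and remain pairwise coprime modulo $p$. Hence Theorem~\ref{thm:control} applies in every coordinate, and part (2) gives
\begin{equation}\label{eq:char}
\Lambda(f_0,\dots,f_k)=\Lambda\bigl(\E(f_0\mid\cZ),\dots,\E(f_k\mid\cZ)\bigr).
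\end{equation}
A product of models is a model. By part (1), any finitely many bounded $\cZ$-measurable functions can be approximated in $L^2$, with the same bounds, by continuous functions of a single reduced model.

Let $V_j\subseteq\R^{k+1}$ be spanned by the vectors $(Q_0(w)^j,\dots,Q_k(w)^j)$ with $w\in\Z^n$. It is the annihilator of the identities of degree $j$. Given a graded nilmanifold, let $G^Q\subseteq G^{k+1}$ be the rational subgroup whose Lie algebra is \emph{generated} by $\bigoplus_j\g_j\otimes V_j$. Put
$$\Gamma^Q=G^Q\cap\Gamma^{k+1},\qquad Y=G^Q/\Gamma^Q\subseteq(G/\Gamma)^{k+1}.$$

\begin{lemma}\label{lem:count}
If $\pi$ is reduced, then $(\pi(Q_0(w)),\dots,\pi(Q_k(w)))$ is distributed according to the Haar measure $m_Y$.
\end{lemma}
\begin{proof}
Define homomorphisms $\iota_w:G\to G^Q$ by $\iota_w(b)=(D_{Q_i(w)}b)_i$. Then $g(w)=\iota_w(a)$ is a $p$-periodic polynomial sequence, for the filtration that places degree $j$ at level $2j$. Suppose that a horizontal character $\eta$ of $G^Q$ is integer-valued on $g$.

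For standard $w$, the composite $\eta\circ\iota_w$ is a horizontal character of $G$. Since $g(\lambda w)=\iota_w(D_{\lambda^2}a)$, the polynomial $x\mapsto\eta(\iota_w(D_xa))$ vanishes modulo $1$ at all squares. By Lemma~\ref{lem:periodic} it is $1/p$ times a polynomial over $\F$ of bounded degree, so it vanishes identically modulo $1$. As $\pi$ is reduced, $\eta\circ\iota_w=0$. The images of the $\iota_w$ generate $G^Q$, so $\eta=0$. Now apply Lemma~\ref{lem:equi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:true} assuming Theorem~\ref{thm:control}]
We must show that $\|f_0\|_{U^{d+1}}=0$ implies $\Lambda(f_0,\dots,f_k)=0$. Choose a reduced model and continuous $F_i$, bounded by $1$, with $\|\E(f_i\mid\cZ)-F_i\circ\pi\|_2\le\varepsilon$. By \eqref{eq:char} and Lemma~\ref{lem:count},
$$\Lambda(f_0,\dots,f_k)=\int_YF_0\otimes\dots\otimes F_k\,dm_Y+O_k(\varepsilon).$$

Let $G_{>d}=\exp\bigoplus_{j>d}\g_j$. By hypothesis $(1,0,\dots,0)\in V_j$ for all $j>d$, so $G^Q$ contains $G_{>d}\times\{1\}^k$. We may therefore replace $F_0$ in the integral by its average $\overline F_0$ over the compact $G_{>d}$-orbits.

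The function $\overline F_0\circ\pi$ is a uniform limit of Lipschitz nilsequences of degree at most $d$, and is constant if $d=0$. So it is orthogonal to $f_0$, by the converse in Theorem~\ref{thm:inverse}. Hence
$$\|\overline F_0\|_2^2=\bigl\langle F_0\circ\pi-\E(f_0\mid\cZ),\,\overline F_0\circ\pi\bigr\rangle\le\varepsilon\|\overline F_0\|_2.$$
Thus $\Lambda(f_0,\dots,f_k)=O_k(\varepsilon)$ for every $\varepsilon>0$.
\end{proof}

\subsection{Positivity}
A \emph{Bohr set} is a set $\{w\in\F^n:\pi(Q_i(w))\in\mathcal N\text{ for all }i\}$, where $\pi$ is a reduced model and $\mathcal N$ is an open neighborhood of the identity coset. Bohr sets have positive measure, by Lemma~\ref{lem:count}. A finite intersection of Bohr sets is a Bohr set, by Lemma~\ref{lem:models}(1) applied to the product model.

\begin{lemma}\label{lem:positive}
Let $f:\F\to[0,1]$ be $\cZ$-measurable with $\alpha=\int f>0$.
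\begin{enumerate}
\item If $(1,1,\dots,1)\in V_j$ for all $j$, then $\Lambda(f,\dots,f)>0$.
\item If $(0,1,\dots,1)\in V_j$ for all $j$, then there are a Bohr set $\mathcal B$ and $c>0$ such that $\Lambda(f,\dots,f)\ge c\int_{\mathcal B}f(Q_0(w))\,dw$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=\{0,\dots,k\}$ in case (1) and $I=\{1,\dots,k\}$ in case (2). Fix $0<\varepsilon<\alpha$ with
$$c':=(\alpha-\varepsilon)^{k+1}-(2k+3)\varepsilon>0.$$
Choose a reduced model $\pi$ and a continuous $F:G/\Gamma\to[0,1]$ with $\|f-F\circ\pi\|_1\le\varepsilon$.

Let $\Delta$ be the copy of $G$ embedded diagonally in the coordinates $I$ and trivially in any other. By hypothesis $\Delta\subseteq G^Q$. Let $\nu$ be the invariant probability measure on the $\Delta$-orbit of the identity coset in $Y$, and put $\nu_h=h_*\nu$. For $h$ in a small compact neighborhood $O$ of the identity in $G^Q$,
\begin{equation}\label{eq:near}
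\int\prod_{i\in I}F(y_i)\,d\nu_h\ge\int F^{|I|}-\varepsilon\ge(\alpha-\varepsilon)^{k+1}-\varepsilon.
\end{equation}
The Haar average of $\nu_h$ over $h\in O$ has the form $\varrho\,m_Y$. Here $\varrho$ is bounded, and is bounded below by a positive constant on $Y\cap\mathcal N^{k+1}$ for some $\mathcal N$. Let $\mathcal B$ be the corresponding Bohr set.

We now pass to finer models without changing $\varrho$. Let $\tilde\pi$ be obtained by reducing the product of $\pi$ with any other model. It comes with a graded homomorphism $\sigma:\tilde G\to G$ such that $\sigma\circ\tilde\pi=\pi$. Since $\pi$ is Haar distributed, $\sigma$ is onto, and hence so is $\tilde G^Q\to G^Q$.

The fiber of $\tilde Y\to Y$ over the identity coset is a compact homogeneous space of a nilpotent group, so it has a unique invariant probability measure. The translates of this measure form an equivariant family of measures on all the fibers. Use them to lift $\nu_h$ to a measure $\tilde\nu_h$ on $\tilde Y$. Then $\tilde\nu_h$ is invariant under $\tilde h\tilde\Delta\tilde h^{-1}$, where $\tilde h\in\tilde G^Q$ is any lift of $h$. The average of the $\tilde\nu_h$ is $(\varrho\circ\sigma)\,m_{\tilde Y}$.

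Let $\tilde F:\tilde G/\tilde\Gamma\to[0,1]$ be continuous with $\|f-\tilde F\circ\tilde\pi\|_1\le\varepsilon$. Put $W=1$ in case (1) and $W=\tilde F(y_0)$ in case (2). The measure $W\tilde\nu_h$ is still invariant under $\tilde h\tilde\Delta\tilde h^{-1}$. Call its mass $\theta_h$. By invariance, its image in $Y$ is $\theta_h\nu_h$, and its marginal in each coordinate $i\in I$ is $\theta_h$ times Haar measure. Since $\|\tilde F-F\circ\sigma\|_1\le2\varepsilon$, we deduce from \eqref{eq:near} that
$$\int W\prod_{i\in I}\tilde F(y_i)\,d\tilde\nu_h\ge c'\theta_h.$$
Averaging over $h$ gives
$$\|\varrho\|_\infty\int\prod_{i=0}^k\tilde F(y_i)\,dm_{\tilde Y}\ge c'\int W\cdot(\varrho\circ\sigma)\,dm_{\tilde Y}.$$
Apply Lemma~\ref{lem:count} to both sides, and let $\tilde F\circ\tilde\pi\to f$ in $L^1$. In case (1) the right side equals $c'$. In case (2) its limit is at least a fixed positive multiple of $\int_{\mathcal B}f(Q_0(w))\,dw$.
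\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:density} and~\ref{thm:color} assuming Theorem~\ref{thm:control}]
Assume condition (1) of Theorem~\ref{thm:density}. If (2) failed, we would obtain a set $A\subseteq\F$ of positive measure with $\Lambda(1_A,\dots,1_A)=0$. This contradicts \eqref{eq:char} and Lemma~\ref{lem:positive}(1).

Conversely, take an identity of degree $j$ with $c=\sum c_i\ne0$. By Gauss sum estimates, the set
$$A=\Bigl\{z\in\F_p:\Bigl\|\frac{z^j}{p}-\frac1{2c}\Bigr\|_{\R/\Z}<\frac1{4\sum|c_i|}\Bigr\}$$
has density bounded below. If every $Q_i(w)$ lay in $A$, then $0=\sum c_iQ_i(w)^j/p$ would be within $1/4$ of $1/2$ modulo $1$. So (2) fails.

For Theorem~\ref{thm:color}, let $\F=A_1\cup\dots\cup A_r$ be a limit of colorings, and put $f_m=\E(1_{A_m}\mid\cZ)$. These functions sum to $1$, and an intersection of $r$ Bohr sets has positive measure. So some $m$ has $\int_{\mathcal B}f_m(Q_0(w))\,dw>0$ for every Bohr set $\mathcal B$. By \eqref{eq:char} and Lemma~\ref{lem:positive}(2), $\Lambda(1_{A_m},\dots,1_{A_m})>0$.
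\end{proof}

\section{Proof of the uniformity estimate}\label{sec:control}
This section is finitary and uses nothing from Section~\ref{sec:reduce}. We start with binary forms and an extra dilation variable.

\begin{prop}\label{prop:binary}
For every $k\ge1$ and $0<\varepsilon<1$ there are $s$ and $\delta>0$ such that the following holds. Let $q>1/\delta$ be odd, and let $Q_0,\dots,Q_k$ be nonzero, pairwise coprime binary quadratic forms over $\F_q$, with $Q_0$ admissible. If $f_0,\dots,f_k:\F_q\to[-1,1]$ and $\|f_0\|_{U^s}\le\delta$, then
$$\Bigl|\E_{x\in\F_q^\times}\E_{v\in\F_q^2}\prod_{i=0}^kf_i(xQ_i(v))\Bigr|<\varepsilon.$$
\end{prop}

\begin{proof}
Suppose that the average has size at least $\varepsilon$, and put $\kappa=\varepsilon^{2^k}$. We shall choose $\eta>0$ small in terms of $k$ and $\kappa$, then an integer $K$ large, and finally $s$ and $\delta$. Implied constants may depend on $k$ and $K$.

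After a linear change of variables and a rescaling of $Q_1,\dots,Q_k$, we may assume that
$$Q_0=v_1v_2,\qquad Q_i=v_1^2+c_iv_1v_2+e_iv_2^2\quad(1\le i\le k).$$
Put $P_i(t)=t^2+c_it+e_i$. The polynomials $t,P_1,\dots,P_k$ are pairwise coprime. Let $\F_q'$ be the set of points of $\F_q$ at which none of them vanishes.

\medskip
\textbf{Step 1: The symmetries.}
Let $\mathrm{GL}_2(\F_q)$ act on $\Omega=\F_q^\times\times\F_q^2$ by $g(x,v)=(x/\det g,gv)$. Let it act on forms, on the right, by $(Q|g)(v)=Q(gv)/\det g$. Let $T_i$ be the stabilizer of $Q_i$; it contains the scalars. A function $\Omega\to[-1,1]$ has \emph{type $i$} if it is $T_i$-invariant. For instance, $F_i(x,v)=f_i(xQ_i(v))$ has type $i$. Put
$$b(u,y)=\begin{pmatrix}1&u\\0&y\end{pmatrix},\qquad g_t=\begin{pmatrix}t&-1\\1&0\end{pmatrix},$$
so that
\begin{equation}\label{eq:law}
b(u',y')\,b(u,y)=b(u+u'y,\,y'y).
\end{equation}
Define $b_i(t)=b(u_i(t),r_i(t))$, where
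$$u_0=0,\quad r_0=\frac1t,\qquad u_i=-\frac{t+c_i}{P_i(t)},\quad r_i=\frac1{P_i(t)}\quad(1\le i\le k).$$
For $t\in\F_q'$, direct expansion gives
\begin{align*}
Q_i|g_t&=P_i(t)v_1^2-(2t+c_i)v_1v_2+v_2^2=Q_i|b_i(t)\qquad(1\le i\le k),\\
Q_0|g_t&=tv_1^2-v_1v_2=Q_0|(g_1b_0(t)).
\end{align*}
In particular, $\tau_i(t):=g_tb_i(t)^{-1}$ lies in $T_i$ for $i\ge1$.

For $F$ of type $j$, write $F^*=F$ if $j\ge1$ and $F^*=F\circ g_1$ if $j=0$. The same identities give $F(g_t\omega)=F^*(b_j(t)\omega)$, and hence
\begin{equation}\label{eq:move}
F(\tau_i(t)\omega)=F^*\bigl(b_j(t)b_i(t)^{-1}\omega\bigr).
\end{equation}

For $i\ge1$, the equation $Q_i|b(u,y)=Q_i$ forces $y=1$ and then $u=0$. So an element $\tau\in T_i$ is determined up to scalars by the point $\tau[1:0]\in\mathbb P^1(\F_q)$. As $\tau_i(t)[1:0]=[t:1]$, the $\tau_i(t)$ represent distinct classes of $T_i$ modulo scalars, and they miss only $O(1)$ classes. Therefore every scalar-invariant $H:\Omega\to[-1,1]$ satisfies
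\begin{equation}\label{eq:torus}
\E_{t\in\F_q'}H(\tau_i(t)\omega)=\E_{\tau\in T_i}H(\tau\omega)+O(1/q).
\end{equation}

\medskip
\textbf{Step 2: Passing to dual functions.}
For $i=1,\dots,k$ in turn, define
$$H_i=F_0\,\Phi_1\cdots\Phi_{i-1}\,F_{i+1}\cdots F_k,\qquad\Phi_i(\omega)=\E_{\tau\in T_i}H_i(\tau\omega).$$
Then $\Phi_i$ has type $i$, and
$$\E H_i\Phi_i=\E\Phi_i^2\ge(\E\Phi_iF_i)^2=(\E H_iF_i)^2.$$
Since $H_{i+1}F_{i+1}=H_i\Phi_i$, induction gives
\begin{equation}\label{eq:stash}
\E_{\omega\in\Omega}F_0\Phi_1\cdots\Phi_k\ge\kappa.
\end{equation}
We write $H_i=\prod_{j\ne i}F_{ij}$, where $F_{ij}$ has type $j$.

\medskip
\textbf{Step 3: A bounded set of substitutions.}
In this step $t_1,\dots,t_K$ are indeterminates. Let $\mathcal C=\{0,\dots,k\}^K$. For $\alpha\in\mathcal C$, let $\alpha^{l\to j}$ be $\alpha$ with its $l$th entry replaced by $j$. Put
$$y_\alpha=\prod_{l=1}^Kr_{\alpha_l}(t_l),\qquad u_\alpha=\sum_{l=1}^Ku_{\alpha_l}(t_l)\prod_{m>l}r_{\alpha_m}(t_m),\qquad\beta_{\alpha,e}=b(u_\alpha+e,\,y_\alpha).$$
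Suppose that $\alpha_l=i$ and $\alpha'=\alpha^{l\to j}$. By \eqref{eq:law} we have $b_jb_i^{-1}=b((u_j-u_i)/r_i,\,r_j/r_i)$, and so
\begin{equation}\label{eq:neighbor}
b_j(t_l)b_i(t_l)^{-1}\beta_{\alpha,e}=\beta_{\alpha',\,e+\rho},
\end{equation}
where
$$\rho=\rho(\alpha,l,j)=u_\alpha-u_{\alpha'}+(u_j-u_i)(t_l)\prod_{m\ne l}r_{\alpha_m}(t_m).$$
Let $R$ be the set of all the $\rho(\alpha,l,j)$. It has $O(1)$ elements and contains $0$.

\begin{claim}\label{claim:inj}
The elements $u_\alpha$, $\alpha\in\mathcal C$, are distinct modulo the $\F_q$-span of $R$.
\end{claim}
\begin{proof}
By coprimality and uniqueness of partial fractions, the functions $1,r_0,\dots,r_k,u_1,\dots,u_k$ are linearly independent. Let $V\subseteq\F_q(t)$ be their span. All the $u_\alpha$ and $\rho$ lie in $V^{\otimes K}\subseteq\F_q(t_1,\dots,t_K)$. Define linear maps $\phi:V\to\F_q$ and $\psi:V\to V$ by
$$\phi(1)=\phi(r_j)=1,\quad\phi(u_j)=0,\qquad\psi(1)=\psi(r_j)=0,\quad\psi(u_j)=u_j.$$
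Let $\Psi_m:V^{\otimes K}\to V$ apply $\psi$ in the $m$th factor and $\phi$ in all the others.

Consider a pure tensor with $u_j$ in position $l$, and with $1$ or some $r_i$ in each other position. Its image under $\Psi_m$ is $u_j$ if $m=l$, and $0$ otherwise. Hence $\Psi_m(u_\alpha)=u_{\alpha_m}$, and
$$\Psi_m(\rho)=u_{\alpha_m}-u_{\alpha'_m}+1_{m=l}(u_j-u_i)=0.$$
As $u_0,\dots,u_k$ are distinct, the class of $u_\alpha$ determines every $\alpha_m$.
\end{proof}

The $h$-fold sumset $hR$ has at most $(h+1)^{|R|}$ elements. So there is $h=O(1)$ for which $E=hR$ satisfies $|E+R|\le2|E|$. Put
$$\Theta=\mathcal C\times E,\qquad N=|\Theta|.$$
Then $2^K\le N\le N_0$, where $N_0$ depends only on $k$ and $K$. For $\theta=(\alpha,e)\in\Theta$, write $u_\theta=u_\alpha+e$ and $\beta_\theta=\beta_{\alpha,e}$. By the claim, the $u_\theta$ are distinct rational functions of bounded degree.

From now on we evaluate at a uniformly random $\mathbf t\in(\F_q')^K$, and $\omega\in\Omega$ is uniform and independent of $\mathbf t$. By the Schwartz--Zippel lemma, the $N$ values $u_\theta(\mathbf t)$ are distinct with probability $1-O(1/q)$. For each $\theta$, the point $\beta_\theta\omega$ is uniform and independent of $\mathbf t$. Thus \eqref{eq:stash} gives
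\begin{equation}\label{eq:spread}
\E_{\mathbf t,\omega}\E_{\theta\in\Theta}F_0(\beta_\theta\omega)\prod_{i=1}^k\Phi_i(\beta_\theta\omega)\ge\kappa.
\end{equation}

\medskip
\textbf{Step 4: The dual functions have a short description.}
For $S\subseteq\mathcal C$, $\alpha\in\mathcal C$, and $1\le i\le k$, put
$$L_i(\alpha)=\{l:\alpha_l=i,\text{ and }\alpha^{l\to j}\in S\text{ for every }j\ne i\}.$$
Choose $\alpha$ uniformly, and include each point in $S$ independently with probability $\eta$. Different values of $l$ involve different coordinates and different neighbors of $\alpha$. So $|L_i(\alpha)|$ is binomial with parameters $K$ and $\eta^k/(k+1)$. Take $K$ large, and in particular $2^K\ge1/\eta$. By averaging, we can fix $S$ with
\begin{equation}\label{eq:sample}
\frac{|S|}{|\mathcal C|}+\sum_{i=1}^k\E_{\alpha\in\mathcal C}\max(1,|L_i(\alpha)|)^{-1/2}\le2\eta.
\end{equation}

For $\theta=(\alpha,e)\in\Theta$, define
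$$X_{i,\theta}=\E_{l\in L_i(\alpha)}H_i\bigl(\tau_i(t_l)\beta_\theta\omega\bigr),$$
with the value $0$ if $L_i(\alpha)$ is empty. Conditionally on $\beta_\theta\omega$, the $t_l$ are still independent and uniform. By \eqref{eq:torus} and a variance estimate,
$$\E_{\mathbf t,\omega}|X_{i,\theta}-\Phi_i(\beta_\theta\omega)|\le\max(1,|L_i(\alpha)|)^{-1/2}+O(1/q).$$
By \eqref{eq:sample}, replacing every $\Phi_i(\beta_\theta\omega)$ by $X_{i,\theta}$ in \eqref{eq:spread} costs at most $2\eta+O(1/q)$.

On the other hand, \eqref{eq:move} and \eqref{eq:neighbor} show that
$$X_{i,\theta}=\E_{l\in L_i(\alpha)}\prod_{j\ne i}F_{ij}^*\bigl(\beta_{\alpha^{l\to j},\,e+\rho(\alpha,l,j)}\,\omega\bigr).$$
The vector $(\prod_iX_{i,\theta})_{\theta\in\Theta}$ is therefore computed from the list
$$F_{ij}^*(\beta_{\alpha',e'}\,\omega)\qquad(1\le i\le k,\ j\ne i,\ \alpha'\in S,\ e'\in E+R)$$
by a rule that depends on neither $\mathbf t$ nor $\omega$. The list has $k^2|S||E+R|\le4k^2\eta N$ entries.

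Round each entry toward zero to a multiple of $\eta$. This changes each coordinate of the vector by at most $k^2\eta$. The resulting vector lies in a fixed set $\Xi\subseteq[-1,1]^\Theta$ with
\begin{equation}\label{eq:entropy}
\log|\Xi|\le4k^2\eta N\log(3/\eta).
\end{equation}
We conclude that
\begin{equation}\label{eq:max}
\kappa\le\E_{\mathbf t,\omega}\max_{\xi\in\Xi}\E_{\theta\in\Theta}\,\xi_\theta F_0(\beta_\theta\omega)+(k^2+2)\eta+O(1/q).
\end{equation}

\medskip
\textbf{Step 5: The values of $f_0$ have no short description.}
We have $Q_0|b(u,y)=v_1v_2+uv_2^2$, which does not depend on $y$. So for $\omega=(x,v)$,
$$F_0(\beta_\theta\omega)=f_0\bigl(a+u_\theta(\mathbf t)c\bigr),\qquad a=xv_1v_2,\quad c=xv_2^2.$$
The pair $(a,c)$ is within $O(1/q)$ of uniform on $\F_q^2$ in total variation. At a cost of $O(1/q)$, we may take it to be uniform and restrict to those $\mathbf t$ for which the $u_\theta(\mathbf t)$ are distinct. Fix such a $\mathbf t$, and write $Z_\theta=f_0(a+u_\theta(\mathbf t)c)$.

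Take $s=N_0$ and $\delta\le2^{-N_0}$. By \eqref{eq:gvn}, $|\E\prod_{\theta\in\Theta'}Z_\theta|\le2^{-N}$ for every nonempty $\Theta'\subseteq\Theta$. Put $\lambda=\kappa/2$. For $|z|\le1$ we have $e^{\lambda z}\le e^{\lambda^2}(1+\lambda z)$. Hence, for each $\xi\in\Xi$,
$$\E\exp\Bigl(\lambda\sum_\theta\xi_\theta Z_\theta\Bigr)\le e^{\lambda^2N}\,\E\prod_\theta(1+\lambda\xi_\theta Z_\theta)\le2e^{\lambda^2N}.$$
Summing over $\xi$ and applying Jensen's inequality, we get
$$\E\max_{\xi\in\Xi}\E_{\theta\in\Theta}\,\xi_\theta Z_\theta\le\lambda+\frac{\log(2|\Xi|)}{\lambda N}.$$
Together with \eqref{eq:entropy}, \eqref{eq:max}, and $N\ge1/\eta$, this yields
$$\frac\kappa2\le\frac{2(4k^2+1)\eta\log(3/\eta)}{\kappa}+(k^2+2)\eta+O(1/q).$$
This is false if $\eta$ is small in terms of $k$ and $\kappa$, and $\delta$ is then small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
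Taking real and imaginary parts does not increase Gowers norms, so we may assume that the $f_i$ are real.

\textbf{Case 1: $n=2$.}
Let $\chi$ be the quadratic character of $\F_q$. Dilating $v$ multiplies all the $Q_i(v)$ by a common square, so
$$\E_v\prod_if_i(Q_i(v))=\E_{x\in\F_q^\times}\E_v\,(1+\chi(x))\prod_if_i(xQ_i(v)).$$
Choose a nonzero linear form $L$ that divides no $Q_i$. Then $\chi(x)=\chi(xL(v)^2)$ unless $L(v)=0$. Apply Proposition~\ref{prop:binary} to the forms $Q_0,\dots,Q_k,L^2$ twice, with the last function equal to $1$ and to $\chi$.

\textbf{Case 2: $n\ge3$.}
We restrict to planes. Call a pair $(w,w')$ \emph{good} if the binary forms $Q_i(v_1w+v_2w')$ have nonzero pairwise resultants, and the one with $i=0$ has a nonzero square as its discriminant.

The common zeros of two coprime forms have codimension two in $\mathbb P^{n-1}(\overline{\F}_q)$, so some line misses them. Each resultant is thus a nonzero polynomial of bounded degree in $(w,w')$, and it vanishes with probability $O(1/q)$.

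Now fix $w$ with $Q_0(w)\ne0$. The discriminant is a quadratic form in $w'$ of rank $\operatorname{rank}Q_0-1$. If $Q_0$ has rank at least three, the discriminant is a nonzero square with probability $\tfrac12+O(1/q)$. If $Q_0$ is a product of two independent linear forms, the probability is $1+O(1/q)$. In either case the main term does not depend on $w$. So the first vector of a random good pair is within $O_k(1/q)$ of uniform in total variation.

The set of good pairs is invariant under changes of basis of the plane. Hence
$$\E_w\prod_if_i(Q_i(w))=\E_{(w,w')\text{ good}}\,\E_{v\in\F_q^2}\prod_if_i\bigl(Q_i(v_1w+v_2w')\bigr)+O_k(1/q).$$
Case 1 is uniform in the forms, so it bounds every inner average.
\end{proof}

\section{Limitations and AI acknowledgement}
Step 5 uses the two roots of $Q_0$ in $\F_q$, and we cannot control a function attached to an irreducible binary form. The ultraproduct argument gives no explicit constants in Theorems~\ref{thm:true}--\ref{thm:color}. Steps 2--4 use a probability measure on $\Omega$ that is invariant under all of $\mathrm{GL}_2$. There is no $\mathrm{GL}_2(\mathbb Q)$-invariant mean on $\mathbb P^1(\mathbb Q)$, so the proof does not carry over as it stands to the integers.

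This paper was written by an AI model and has not been refereed.

\end{document}
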